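# The Dependence of the Limiting Stokes Wave on Depth

Claude

*Autonomous unpublished manuscript*

**Abstract.** The limiting Stokes wave, whose crest is a stagnation point, is studied as a function of the mean depth $d$ at fixed wavelength. We prove that its steepness, speed and crest elevation increase strictly with $d$ on all of $(0,\infty)$, and that the profiles in different depths are nested. In shallow water, we show that the steepness, speed and energy are explicit algebraic functions of $d$, up to exponentially small errors. Finally, we show that the steepness and speed approach their deep-water values at the exact rate $e^{-2d}$.

## 1. Introduction

Irrotational gravity waves on a two-dimensional ideal fluid of mean depth $d$ are governed by the Euler water wave problem

$$
\begin{aligned}
\nabla^2\phi&=0, && -d<y<\eta(x,t),\\
\phi_y&=0, && y=-d,\\
\eta_t+\phi_x\eta_x=\phi_y,\qquad \phi_t+g\eta+\tfrac12|\nabla\phi|^2&=0, && y=\eta(x,t),
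\end{aligned}
$$

for the velocity potential $\phi$ and the surface elevation $\eta$. A Stokes wave is a symmetric periodic traveling solution that is monotone from crest to trough. Stokes [17] predicted a limiting wave with a $120^\circ$ corner at its crest. Building on Keady and Norbury [7], Toland [18] and Amick and Toland [3] proved that limiting waves exist. Amick *et al* [2] and Plotnikov [15] confirmed the angle. In infinite depth, Plotnikov and Toland [16] found a limiting wave that is convex between crests, and Kobayashi [9] gave a computer-assisted proof of uniqueness. Recently, Lokharu [12] proved that every limiting wave in finite depth is convex.

What is known about the dependence of this wave on $d$ comes mostly from approximation and computation. For wavelength $2\pi$, Miche [14] proposed the formula $0.142\tanh d$ for the limiting steepness. Accurate values were computed by Cokelet [6], Williams [19], and Zhong and Liao [20]. Byrnes *et al* [5] tabulated the limiting steepness $\mathcal S_{\lim}$, speed and energy $\mathcal H_{\lim}$ in fixed physical depth. They observed that these quantities are monotone in $d$ and fitted them to powers of a dispersion relation. They also suggested that the fits are the first terms of asymptotic expansions. Aghayev *et al* [1] continued these computations. On the rigorous side, Amick and Toland [3] showed by compactness that long periodic waves approach solitary waves. We know of no published proof of monotonicity in the depth, or of a rate of convergence for limiting waves at either end of the depth range.

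We prove the following for wavelength $2\pi$.

- The limiting steepness and speed are strictly increasing functions of $d\in(0,\infty)$. The ratio of wave height to trough depth is strictly decreasing (Theorem 1).
- As $d\to0$,
$$\mathcal S_{\lim}=\frac{\alpha}{2M}\Big(\sqrt{1+2Md/\pi}-1\Big)$$
up to an exponentially small error, where $\alpha$ and $M$ are the amplitude and mass of the limiting solitary wave. Similar formulas hold for the speed and the energy. They give the expansions anticipated in [5] to all orders (Theorem 2).
- As $d\to\infty$, the steepness and speed differ from their limits by amounts of exact order $e^{-2d}$ (Theorem 3).

The monotonicity of the energy, also observed in [5], is not proved here.

Section 2 formulates the problem in conformal variables. Section 3 compares two smooth waves of equal height, and Section 4 gives a stability estimate for limiting waves. These are combined in Section 5 to prove monotonicity. Section 6 treats shallow and deep water.

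## 2. Problem Formulation

We set $g=1$ and work in the frame of the wave, with a crest at $x=0$ and the next trough at $x=\Lambda=L/2$. Let $q$ be the fluid speed, with value $q_T$ at the trough. Let $s$ be the depth below the stagnation level, so that $q^2=2s$ on the surface. The bed is at $s=D$.

The potential $\varphi$ of the steady flow and the flux $\psi$, measured down from the surface, map half a period onto the rectangle $0<\varphi<\Phi$, $0<\psi<Q$. The angle $\theta$ at which the streamlines descend is harmonic and conjugate to $\log q$. It vanishes on the bed and on both vertical sides. On the surface, $F=q^3/3$ satisfies $F'=\sin\theta$ and $-\theta_\psi=F'/(3F)$. This gives Nekrasov's equation

$$
\theta=Kp,\qquad p=\frac{F'}{F},\qquad F(\varphi)=F(0)+\int_0^\varphi\sin\theta. \tag{1}
$$

Here $K=K_{\Phi,Q}$ multiplies $\sin k\varphi$, $k\in(\pi/\Phi)\mathbb N$, by $\tanh(kQ)/(3k)$. Its kernel is symmetric. By the maximum principle, the kernel is positive and increases with $\Phi$ and $Q$, and

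$$
K1\le \frac Q3,\qquad K(\varphi,\varphi')\le K_{\infty,\infty}(\varphi,\varphi')=\frac1{3\pi}\log\left|\frac{\varphi+\varphi'}{\varphi-\varphi'}\right|. \tag{2}
$$

A *wave* is a solution of (1) with $\Phi,Q$ finite and $0<\theta<\pi/2$ on $(0,\Phi)$. It is *smooth* if $F(0)>0$ and *limiting* if $F(0)=0$.

Along the surface $dx=q^{-1}\cos\theta\,d\varphi$, and we write the profile as $s=s(x)$ or $x=X(s)$. The crest-to-trough height is $H$, the steepness is $\mathcal S=H/L$, and the depth under the trough is $d_T$. The speed $c$, conformal depth $h$, mean level $a$ and mean depth $d$ satisfy

$$
c=\frac\Phi\Lambda,\quad h=\frac Qc,\quad a=\frac1\Lambda\int_0^\Lambda s\,dx,\quad d=D-a,\quad D=h+\frac1\Phi\int_0^\Phi s\,d\varphi. \tag{3}
$$

The last identity follows by integrating $s_\psi=x_\varphi$ over the rectangle. The energy per wavelength is the sum of its potential and kinetic parts,

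$$
\mathcal H=\int_0^\Lambda(s-a)^2dx+c^2\Lambda(d-h). \tag{4}
$$

The velocity on the bed has $x$-average $c$, and its square has $x$-average $2a$, see [13].

**Remark.** Multiplying all lengths by $k$, and $\Phi,Q$ by $k^{3/2}$, maps waves to waves. We use this scaling freely. For a limiting wave, $a$ is the elevation of the crest above the mean level. The speed parameter in the Babenko equation of [5] is $\sqrt{2a}$, which differs from $c$ in finite depth [1]. Theorems 1 and 2 cover both speeds.

We use three known results.

**(A)** For each $\Phi,Q$, a connected set of smooth waves bifurcates from a uniform stream and contains waves with $F(0)$ arbitrarily small. Any sequence in this set with $F(0)\to0$ has a subsequence along which $\theta$ converges, locally uniformly on $(0,\Phi]$, to a limiting wave [3, 7].

**(B)** The flow extends analytically across the surface, away from stagnation points [10].

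**(C)** For every limiting wave, $\theta(0+)=\pi/6$ [2, 15], and $\theta$ is strictly decreasing along the surface [12, Theorem 2.1].

We also need two sets of bounds. Their proofs adapt classical arguments, compare [18] and [8].

**Lemma 1.** *Every wave satisfies $F(\varphi)\ge \frac{2}{3\pi^2}\varphi\tanh(\pi Q/\varphi)$. Given $0<\varphi_1<\Phi_0$ and $Q_0>0$, there is $c_0>0$ such that $\theta(\varphi_1)\ge c_0$ for all limiting waves with $\Phi\ge\Phi_0$ and $Q\ge Q_0$.*

*Proof.* On $(0,\Phi_0)$ we have $\theta\ge K_{\Phi_0,Q_0}(\sin\theta)/F(\Phi_0)$. Integrating against $\sin(\pi\varphi/\Phi_0)$ and using $\theta\le\frac\pi2\sin\theta$ gives the first bound.

For a limiting wave, this bounds $\int_0^{\Phi_0}\sin\theta$ from below. Since $\sin\theta\le1$, a fixed part of the integral comes from a fixed compact subinterval of $(0,\Phi_0)$. The kernel $K_{\Phi_0,Q_0}(\varphi_1,\cdot)$ has a positive lower bound there, and $F(\Phi_0)\le\Phi_0$. The second claim follows. ∎

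**Lemma 2.** *Every limiting wave satisfies $D>2H$, $h<d<2h$ and $F(\Phi)<Q$.*

*Proof.* Let $(u,v)$ be the velocity. The flow force $\int\big(s+\frac12(u^2-v^2)\big)ds$ is the same on every vertical section. Under the crest, $\int u^2ds>Q^2/D$ by the Cauchy–Schwarz inequality. Under the trough, $\int u^2ds\le q_TQ$, because $q\le q_T$ by the maximum principle. Hence

$$H^2<q_TQ-Q^2/D\le q_T^2D/4=HD/2.$$

By (3), $h\ge D-H>D/2$, so $d<2h$ and $H<h$. The kinetic energy is positive, so $h<d$. By (C), $s(x)\ge Hx/\Lambda$, and therefore $c\ge\Lambda^{-1}\int_0^\Lambda\sqrt{2s}\,dx\ge\frac23q_T$. Thus $F(\Phi)=\frac23q_TH<ch=Q$. ∎

## 3. Comparing Smooth Waves of Equal Height

Lokharu [12] obtains convexity by following a nodal line of the scaling derivative of a single wave. We apply nodal lines and sliding to the difference of two waves. One line starts at the crest and another at the trough.

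Let $Y(x,\psi)$ be the value of $s$ on the streamline $\psi$. It satisfies

$$
(1+Y_x^2)Y_{\psi\psi}-2Y_xY_\psi Y_{x\psi}+Y_\psi^2Y_{xx}=0,\qquad 1+Y_x^2=2YY_\psi^2\ \text{ on }\psi=0, \tag{5}
$$

with $Y(x,Q)=D$ and $Y_\psi>0$. It is even about $x=0$ and $x=\Lambda$. Also, $Y_x>0$ for $0<x<\Lambda$ and $0\le\psi<Q$.

**Proposition 1.** *Let two different smooth waves have the same crest speed and the same trough speed. Label them so that $\ell=\Lambda_2-\Lambda_1\ge0$. Then $\ell>0$, $Q_1>Q_2$, $D_1>D_2$, and $X_2-X_1$ is strictly increasing. Moreover,*

$$
Y_1(0,\psi)\le Y_2(0,\psi),\qquad Y_1(\Lambda_1,\psi)\ge Y_2(\Lambda_2,\psi),\qquad 0\le\psi\le Q_2. \tag{6}
$$

*Proof.* For real $\tau$, put

$$w_\tau(x,\psi)=Y_1(x,\psi)-Y_2(x+\tau,\psi)$$

on $R=[0,\Lambda_1]\times[0,\min(Q_1,Q_2)]$. We call $\psi=0$ the top edge. Its ends are the crest $O=(0,0)$ and the trough $P=(\Lambda_1,0)$. By hypothesis, $w_0(O)=w_\ell(P)=0$. The function $w_0$ is even about the left edge, and $w_\ell$ is even about the right edge.

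By (B) and reflection in the bed, $w_\tau$ is analytic near $R$. It is not identically zero. Otherwise the waves would share their streamlines down to the first flat one, and would coincide.

**Step One. Nodal paths.** By (5), $w_\tau$ solves a linear elliptic equation with no zeroth-order term. On the top edge, $w_\tau=\partial_xw_\tau=0$ implies $\partial_\psi w_\tau=0$. The strong maximum principle and Hopf's lemma then show that $w_\tau$ takes both signs in $\psi>0$ near each of its zeros in the interior or on the top edge. By evenness, $w_0$ takes both signs inside $R$ near $O$, and so does $w_\ell$ near $P$.

By analyticity, the zero set is a finite graph. It has no interior endpoints, because of these sign changes. It has no closed loops, by the maximum principle. Call a simple curve in this graph a *nodal path* if it runs through the interior of $R$ and has its ends on $\partial R$. Then a nodal path starts at each zero on the open top edge. There is also a nodal path $\Gamma$ of $w_0$ starting at $O$, and a nodal path $\Gamma'$ of $w_\ell$ starting at $P$.

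**Step Two. For $0\le\tau\le\ell$, no nodal path has both ends on the top edge.** Suppose that such a path $\gamma$ cuts off a region $U$. The horizontal line through a point $(x,\psi)\in\overline U\setminus\gamma$ meets $\gamma$ on both sides of that point. Since both $Y_i$ increase in $x$, there is a unique $\rho=\rho(x,\psi)$ with

$$0<x+\rho<\Lambda_2,\qquad Y_2(x+\rho,\psi)=Y_1(x,\psi).$$

The function $\rho$ is continuous on $\overline U$, equals $\tau$ on $\gamma$, and is not constant. It therefore has an extreme value $\tau^*$ at a point of $\overline U\setminus\gamma$. Then $w_{\tau^*}$ vanishes at that point without changing sign, contrary to Step One.

**Step Three. Both paths end at the same point of the bottom edge.** The path $\Gamma$ cannot end on the closed left edge, since reflection would produce a closed loop. Likewise, $\Gamma'$ cannot end on the closed right edge.

The two paths do not meet inside $R$. For $\ell>0$ this holds because $w_0>w_\ell$ there, and for $\ell=0$ it follows from Step Two. Hence they end at points $A$ and $A'$ of the open bottom edge, with $x_A\le x_{A'}$.

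If $Q_1=Q_2$, then $w_0$ is constant on the bottom edge, hence zero there. The maximum principle gives $w_0\equiv0$ to the left of $\Gamma$, which is impossible. So $Q_1\neq Q_2$, and $\partial_xw_\tau\ne0$ on the open bottom edge for $0\le\tau\le\ell$. Thus $w_\tau$ has at most one zero on that edge, and its zero set near such a point is a single arc.

If $\ell=0$, then $\Gamma$ and $\Gamma'$ share this arc, a contradiction. So $\ell>0$. If $Q_1<Q_2$, then $w_\tau=D_1-Y_2(x+\tau,Q_1)$ on the bottom edge, which gives $x_{A'}=x_A-\ell<x_A$. Therefore $Q_1>Q_2$.

On the bottom edge, $w_\tau=Y_1(x,Q_2)-D_2$ is now independent of $\tau$ and increasing in $x$. So $A=A'$ and $D_2=Y_1(A)<D_1$. Apply the maximum principle to the left of $\Gamma$ and to the right of $\Gamma'$. It gives $w_0<0$ on the left edge except at $O$, and $w_\ell>0$ on the right edge except at $P$. This proves (6).

**Step Four. The profiles.** Let $0\le\tau\le\ell$. Since $w_\ell\le w_\tau\le w_0$, the only zero of $w_\tau$ on $\partial R$ off the top edge is $A$. Every zero on the top edge is therefore joined to $A$ by a nodal path. Two such paths would merge before reaching $A$, contrary to Step Two.

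Hence the continuous function $X_2-X_1$, which goes from $0$ at the crest to $\ell$ at the trough, takes each value in $[0,\ell]$ exactly once. It is therefore strictly increasing. ∎

## 4. Limiting Waves in a Fixed Conformal Depth

Li and Yang [11] compare near-limiting waves in infinite depth through the quantity $\sigma=\log(F_1/F_2)$. We estimate the same quantity for limiting waves in different depths, using an energy identity to which convexity gives a sign.

By a *convex solution* we mean a solution of (1), possibly with $\Phi=\infty$, for which $F(0)=0$, $\theta(0+)=\pi/6$, and $\theta$ is positive and nonincreasing. Such a solution has $F$ concave, so $0\le p\le1/\varphi$.

**Lemma 3.** *Let $\theta_1$ be a limiting wave with parameters $\Phi\ge1$ and $Q$, and put $K=K_{\Phi,Q}$. Let $\theta_2$ be a convex solution with $\Phi_2\ge\Phi$ and $Q_2\ge Q$. Suppose that, for positive constants $\varphi_1<\Phi$, $c_0$, $C_0$ and $\gamma<1$,*

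$$\theta_1(\varphi_1),\,\theta_2(\varphi_1)\ge c_0,\qquad F_1,\,F_2,\,K1\le C_0,\qquad K1\le\gamma F_2\ \text{ on }(\varphi_1,\Phi).$$

*Set $r=\theta_2-Kp_2$ and $\varepsilon^2=\int_0^\Phi r^2/F_2$. Then, for $j\in\{-1,1,2,3\}$ and $n\in\{0,1\}$,*

$$
|q_1(\Phi)-q_2(\Phi)|+\|\theta_1-\theta_2\|_{L^2(0,\Phi)}+\int_0^\Phi\big|q_1^j\cos^n\theta_1-q_2^j\cos^n\theta_2\big|\,d\varphi\le C\Phi^2\varepsilon, \tag{7}
$$

*where $C$ depends only on $\varphi_1,c_0,C_0,\gamma$.*

*Proof.* **Step One. An identity.** The ratios $F_i/\varphi$ decrease from $1/2$. Hence $\sigma(0+)=0$, $\sigma'=p_1-p_2$ is integrable, and $|\sigma'|\le1/\varphi$. All the integrals below therefore converge. The hypotheses also give $|\sigma|\le C$. Define

$$m=\frac{\theta_1-\theta_2}{\sin\theta_1-\sin\theta_2}=\left(\int_0^1\cos\big(t\theta_1+(1-t)\theta_2\big)dt\right)^{-1}\in[1,2/\sqrt3].$$

This quantity increases strictly with each $\theta_i$. From (1),

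$$
K\sigma'-r=\theta_1-\theta_2=m\big[F_2\sigma'+(1-e^{-\sigma})\sin\theta_1\big]. \tag{8}
$$

Let $B(\sigma)=e^{-\sigma}-1+\sigma\ge0$. Both angles are nonincreasing, so $d\nu=-d(m\sin\theta_1)$ is a nonnegative measure. Its mass on $[\varphi_1,\Phi]$ is at least $\sin c_0$. Multiply (8) by $\sigma'$ and integrate by parts, using $\sigma(0)=\theta_1(\Phi)=0$:

$$
\int mF_2\sigma'^2-\int\sigma'K\sigma'+\int B(\sigma)\,d\nu=-\int r\sigma'. \tag{9}
$$

**Step Two. Coercivity.** At $\theta_1=0$, $m$ equals $\theta_2/\sin\theta_2$. Hence $m\sin\theta_2-\theta_2$ is nonnegative everywhere, and is at least some $c_1(c_0)>0$ on $(0,\varphi_1]$. Put $\beta=c_1/(2C_0)$ and $W=p_2+\beta$. Since $Kp_2\le\theta_2$,

$$mF_2W-KW\ge m\sin\theta_2-\theta_2+\beta(F_2-K1).$$

The right side is at least $c_1/2$ on $(0,\varphi_1]$, and at least $\beta(1-\gamma)\varphi_1\sin c_0$ on $(\varphi_1,\Phi)$. Also, $mF_2W=m(\sin\theta_2+\beta F_2)$ is bounded. So $KW\le(1-\delta)mF_2W$ for some $\delta>0$ depending only on the stated constants. The Schur test gives

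$$\int\sigma'K\sigma'\le\int\sigma'^2\,\frac{KW}{W}\le(1-\delta)\int mF_2\sigma'^2.$$

**Step Three. The estimate.** From (9) and the Cauchy–Schwarz inequality,

$$\int F_2\sigma'^2+\int B(\sigma)\,d\nu\le C\varepsilon^2.$$

The second term shows that $|\sigma|\le C\varepsilon$ at some point of $[\varphi_1,\Phi]$. Since $F_2\ge\min(\varphi,\varphi_1)\sin c_0$, the first term then gives

$$|\sigma(\varphi)|\le C\varepsilon\,(\Phi+|\log\varphi|)^{1/2}.$$

By (8), $\|\theta_1-\theta_2\|_{L^2}\le C\Phi\varepsilon$. Estimate (7) follows, because $q_1/q_2=e^{\sigma/3}$ and $\|q_i^{j}\|_{L^2}\le C\Phi^{1/2}$. ∎

**Proposition 2.** *Let $L=2\pi$. There is exactly one limiting wave for each conformal depth $h>0$. On each range $h\ge h_0>0$, its quantities $\mathcal S$, $c$, $a$, $d-h$ and $\mathcal H$ are Lipschitz functions of $e^{-2h}$.*

*Proof.* Existence follows from (A). Take two limiting waves with $h_0\le h_1\le h_2$, and rescale them so that $\Phi=\pi$ and $Q_i=h_i$.

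The function $K1\le K_{\pi,\infty}1$ tends to zero as $\varphi\to\pi$, uniformly in $h_1$. By Lemma 1, the hypotheses of Lemma 3 hold for some $\varphi_1$ close to $\pi$, with constants depending only on $h_0$. The kernel of $K_{\pi,h_2}-K_{\pi,h_1}$ is

$$\frac2{3\pi}\sum_{n\ge1}\frac{\tanh nh_2-\tanh nh_1}{n}\sin n\varphi\,\sin n\varphi'\le C\varphi\varphi'\,\big(e^{-2h_1}-e^{-2h_2}\big).$$

Since $\varphi'p_2(\varphi')\le1$, we get $\varepsilon\le C(e^{-2h_1}-e^{-2h_2})$. For $h_1=h_2$, (7) gives $\theta_1=\theta_2$.

In general, (3) and (4) express the listed quantities through $q_T$ and the integrals in (7). In the present scaling $\Lambda$ is bounded above and below, so the Lipschitz bounds survive the return to $L=2\pi$. ∎

## 5. Monotonicity in the Physical Depth

**Theorem 1.** *Let $L=2\pi$. For each $d>0$ there is exactly one limiting wave of mean depth $d$. Its conformal depth is a continuous, strictly increasing function of $d$. Moreover:*

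1. *$\mathcal S_{\lim}$, $c_{\lim}$ and $a_{\lim}$ are continuous and strictly increasing in $d$.*
2. *$H/d_T$ and $c_{\lim}^2/\mathcal S_{\lim}^3$ are strictly decreasing in $d$.*
3. *If two limiting waves are drawn with a common crest, the one in deeper water lies strictly below the other for $0<x\le\pi$. It is also steeper at every common level below the crest.*

*Proof.* **Step One. Passing to limiting waves.** Take two limiting waves with different conformal depths. On each of the corresponding connected sets in (A), the ratio of crest speed to trough speed is continuous. It is close to $1$ near the bifurcation point, and it takes arbitrarily small values by Lemma 1.

For each $n\ge2$, choose a wave from each set for which this ratio is $1/n$. Then $F(0)\le n^{-3}(F(0)+\Phi)$, so $F(0)\to0$. By (A) and Proposition 2, the chosen waves converge to the two given waves. Lemma 1 gives the uniform bound $1/q\le C\varphi^{-1/3}$. Hence the profiles converge uniformly, and so do the conformal maps, by the maximum principle.

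Rescale all these waves so that $s=1$ at the trough, and apply Proposition 1. Along a subsequence with a fixed labeling, we obtain for the two limiting waves, now both of height $H=1$,

$$
\ell=\Lambda_2-\Lambda_1\ge0,\qquad X_1'\le X_2'\ \text{ on }(0,1),\qquad Q_1\ge Q_2,\qquad D_1\ge D_2, \tag{10}
$$

together with (6).

If $\ell=0$, the profiles coincide, and so do $\Phi$ and $\theta(\varphi)$. The first sine coefficient of (1) then gives $Q_1=Q_2$, so the conformal depths are equal. Hence $\ell>0$.

Suppose that $D_1=D_2$. The second inequality in (6), at $\psi=Q_2$, forces $Q_1=Q_2$. Then $w_0$ vanishes on the bottom edge of $R$. It is nonnegative and not identically zero on the top edge, and $w_0\ge w_\ell\ge0$ on the right edge. After even reflection, the strong maximum principle gives $w_0>0$ on the open left edge, contrary to (6). Hence $D_1>D_2$.

**Step Two. The mean depth.** With $A_i=\int_0^1X_i\,ds$, we have $d_i=D_i-1+A_i/\Lambda_i$. By (10), $A_2-A_1\le\ell$. By Lemma 2, $D_1-1>D_2-1>1$. Therefore

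$$
\frac{d_1}{\Lambda_1}-\frac{d_2}{\Lambda_2}>\left(\frac1{\Lambda_1}-\frac1{\Lambda_2}\right)+\frac{A_1-A_2}{\Lambda_2^2}\ge\frac{\ell}{\Lambda_1\Lambda_2}-\frac{\ell}{\Lambda_2^2}>0.
$$

At a common wavelength, wave 1 is thus the one in deeper water. In particular, the map $h\mapsto d$ is injective. It is continuous by Proposition 2, and $h<d<2h$. So it is an increasing homeomorphism of $(0,\infty)$.

**Step Three. The physical quantities.** Since $\Lambda_1<\Lambda_2$ and $D_1>D_2$, wave 1 has the larger steepness and the smaller ratio $H/d_T$. Next,

$$
\Phi=\int_0^H\sqrt{2s}\,\sqrt{1+X'^2}\,ds=\int_0^\Lambda\sqrt{2s(x)}\,dx+\int_0^H\sqrt{2s}\,\big(\sqrt{1+X'^2}-X'\big)ds. \tag{11}
$$

The first expression and (10) give $\Phi_1<\Phi_2$. When $H=1$, the scale-invariant ratio $c^2/(L\mathcal S^3)$ equals $4\Phi^2$. This proves part 2.

Now enlarge wave 1 by the factor $k=\Lambda_2/\Lambda_1>1$, so that the wavelengths agree. Its profile becomes $\widetilde X(s)=kX_1(s/k)$. By (C), $X_1'=\cot\theta_1$ is strictly increasing, so

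$$\widetilde X'(s)=X_1'(s/k)<X_1'(s)\le X_2'(s),\qquad 0<s<1.$$

This proves part 3, and it follows that the enlarged wave has the larger $a$. Both integrals in the last expression of (11) are also larger for this wave, since $\sqrt{1+t^2}-t$ is positive and decreasing. Hence it has the larger speed $c=\Phi/\Lambda$. ∎

## 6. The Limiting Wave in Shallow and Deep Water

### 6.1 Shallow Water

A long wave is expected to resemble a solitary wave on a flat stream [3, 19]. We show that this description is accurate to exponential order for limiting waves.

The proof below constructs a convex limiting solitary wave. Scale it to unit undisturbed depth. Let $c_*$ be its speed, $\zeta$ its elevation, and $\alpha=c_*^2/2$ its amplitude. Define

$$M=\int\zeta\,dx,\qquad N=\int\zeta^2dx,\qquad J=\int(c_*\,dx-d\varphi),$$

with integrals over the whole surface. Let $\lambda\in(0,\pi/2)$ solve $\tan\lambda=c_*^2\lambda$.

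**Theorem 2.** *Let $L=2\pi$. Define $\kappa>0$ by $\kappa+M\kappa^2=d/(2\pi)$, and put $d_0=2\pi\kappa$. For every $0<\mu<\lambda$, the following hold with errors $O(e^{-\pi\mu/d})$ as $d\to0$:*

$$
\begin{gathered}
\mathcal S_{\lim}\simeq\alpha\kappa,\qquad d_T\simeq d_0,\qquad a_{\lim}\simeq d_0(\alpha-M\kappa),\qquad c_{\lim}\simeq d_0^{1/2}(c_*-J\kappa),\\
\mathcal H_{\lim}\simeq\tfrac12d_0^3\big[N-M^2\kappa+(c_*-J\kappa)(c_*M-J-JM\kappa)\big].
\end{gathered}
\tag{12}
$$

*Proof.* Rescale so that $Q=1$. Then $\Phi=\pi/h>\pi/d$, where $h$ and $d$ are the depths before rescaling.

**Step One. The solitary wave.** By Helly's theorem, $\theta$ converges pointwise along some sequence $\Phi\to\infty$ to a nonincreasing function $\theta_*$. It is positive by Lemma 1. By (2), the bound $p\le1/\varphi$ and dominated convergence, it solves (1) with $K_{\infty,1}$. Lemma 2 gives $F_*\le1$, so $\theta_*\to0$ at infinity. Since $\varphi p_*(\varphi)\to1$ as $\varphi\to0$, dominated convergence also gives

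$$\theta_*(0+)=\frac1{3\pi}\int_0^\infty\log\left|\frac{1+t}{1-t}\right|\frac{dt}t=\frac\pi6.$$

Thus $\theta_*$ is a convex solution. Let $q_\infty$ be its speed at infinity. Its undisturbed depth is $b=1/q_\infty$, and $c_*^2=q_\infty^3$.

**Step Two. Supercriticality and decay.** These properties are classical for solitary waves [4]. We check them for $\theta_*$.

Suppose that $q_\infty^3\le1$. The positive function $f(\varphi)=\int_0^1\theta_*(\varphi,\psi)(1-\psi)\,d\psi$ tends to zero at infinity. In terms of surface values,

$$f''=\theta_*-\frac{\sin\theta_*}{3F_*}\le\frac{\theta_*^3}6-3\sin\theta_*\int_\varphi^\infty\sin\theta_*.$$

The last integral is at least $\sin\theta_*(\varphi+1)$. Restricting the integral in (1) to $(\varphi-1,\varphi)$ gives $\theta_*(\varphi+1)\ge C^{-1}\theta_*(\varphi)$ for $\varphi\ge2$. So $f''<0$ for large $\varphi$. A positive concave function on a half-line cannot tend to zero, and hence $q_\infty^3>1$.

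Fix $\mu<\lambda$. Choose $\varphi_0$ so that $q_*^{-3}<\mu\cot\mu<1$ on the surface for $\varphi\ge\varphi_0$. Consider the harmonic function

$$V=\theta_*-Ce^{-\mu\varphi}\sin\mu(1-\psi).$$

For large $C$, it is nonpositive on $\varphi=\varphi_0$. It vanishes on the bed and at infinity, and $-V_\psi\le q_*^{-3}V$ on the surface. For small $\delta>0$, the quotient $V/(1+\delta-\psi)$ therefore has no positive maximum in this half-strip. Thus

$$\theta_*(\varphi,\psi)\le Ce^{-\mu\varphi}. \tag{13}$$

The flow approaches the uniform stream at the same rate, so $M$, $N$ and $J$ are finite.

**Step Three. Comparison with the periodic wave.** For any large $\Phi$, apply Lemma 3 with $\theta_2=\theta_*$. Choose $\varphi_1$ with $3F_*(\varphi_1)>1$. By (2) and Lemmas 1 and 2, the hypotheses hold with constants independent of $\Phi$.

The residual $r$ is the surface value of a bounded harmonic function on the rectangle. This function vanishes on the left side and on the bed, has zero normal derivative on the surface, and equals $\theta_*$ on the right side. By (13),

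$$0\le r\le Ce^{-\mu\Phi}\varphi/\Phi,\qquad \varepsilon\le C\Phi^{1/2}e^{-\mu\Phi}.$$

By (7), each surface integral may be replaced by that of the solitary wave over $(0,\Phi)$. Powers of $\Phi$ in the errors are absorbed by starting with a slightly larger $\mu$. Up to $O(e^{-\mu\Phi})$, we obtain

$$
H\simeq\alpha b,\quad c\simeq q_\infty-\frac{Jb^{3/2}}L,\quad a\simeq\alpha b-\frac{Mb^2}L,\quad \int_0^\Lambda(s-a)^2dx\simeq\frac{Nb^3}2-\frac{M^2b^4}{2L}.
$$

It remains to locate the bed. By (3), $\Phi D=\Lambda+\int_0^\Phi s\,d\varphi$. For the solitary wave, integrating $s_\psi=x_\varphi$ gives

$$\Phi(1+\alpha)b=\int_0^1x_*(\Phi,\psi)\,d\psi+\int_0^\Phi s_*\,d\varphi.$$

Here $x_*(\Phi,\psi)\simeq x_*(\Phi,0)\simeq\Lambda$, by (13) and (7). So $D\simeq(1+\alpha)b$, which gives $d_T\simeq b$ and $d\simeq b+Mb^2/L$. Hence $b/L\simeq\kappa$. Substituting in (4), using $Q=c_*b^{3/2}$, and returning to $L=2\pi$ gives (12). ∎

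Steps Two and Three apply to any convex solution with $\Phi=\infty$, $Q=1$ and bounded $F$. There is thus only one such solution, and the constants in (12) are unambiguous.

Theorem 2 confirms the leading powers $d$, $d^{1/2}$ and $d^3$ fitted in [5]. It also gives

$$\mathcal S_{\lim}=\frac{\alpha}{2\pi}\left(d-\frac{M}{2\pi}d^2+\cdots\right).$$

The quadratic term is nonzero, so no multiple of a rescaled $\tanh d$ is correct beyond leading order.

**Remark.** The published values $\alpha\approx0.8332$ and $M\approx1.9703$ [19] may be substituted in (12). At $d=0.1$ they give $\mathcal S_{\lim}\approx0.01287$ and $\sqrt{2a_{\lim}}\approx0.3947$, in agreement with Table 1 of [5]. At $d=0.25$ they give $\mathcal S_{\lim}\approx0.03089$. The entry $0.03989$ in that table appears to be a misprint, since Lemma 2 implies $H<d$. No numerical value is used in our proofs.

### 6.2 Deep Water

By Proposition 2, the quantities $\mathcal S_{\lim}$, $c_{\lim}$, $a_{\lim}$ and $\mathcal H_{\lim}$ have limits $\mathcal S_\infty$, $c_\infty$, $a_\infty$ and $\mathcal H_\infty$ as $d\to\infty$. The compactness argument of Step One above, now with $\Phi=\pi$ and $Q\to\infty$, shows that these limits belong to a limiting wave in infinite depth. That wave is unique by [9].

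**Theorem 3.** *Let $L=2\pi$. There is $C>1$ such that, for all large $d$,*

$$
C^{-1}e^{-2d}\le\mathcal S_\infty-\mathcal S_{\lim}\le Ce^{-2d},\qquad C^{-1}e^{-2d}\le c_\infty-c_{\lim}\le Ce^{-2d},
$$

*and $|a_\infty-a_{\lim}|+|\mathcal H_\infty-\mathcal H_{\lim}|\le Ce^{-2d}$.*

*Proof.* The upper bounds follow from Proposition 2, because $d-h$ is bounded.

For the lower bounds, scale to $\Phi=\pi$. The mean of $\log q$ on the surface is bounded. Its $n$th cosine coefficient is

$$-\frac2{3\pi n}\int_0^\pi p\sin n\varphi\,d\varphi.$$

These coefficients are bounded, since $p\le1/\varphi$. The first is bounded away from zero by Lemma 1. On the bed they are divided by $\cosh nh$. The variance of the bed velocity, which is $2a-c^2$, therefore lies between positive multiples of $e^{-2d}$. In particular, $2a_\infty=c_\infty^2$.

Returning to $L=2\pi$ and using part 1 of Theorem 1,

$$c_\infty^2-c_{\lim}^2=2(a_\infty-a_{\lim})+(2a_{\lim}-c_{\lim}^2)\ge C^{-1}e^{-2d}.$$

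Part 2 of Theorem 1 gives $(\mathcal S_\infty/\mathcal S_{\lim})^3\ge(c_\infty/c_{\lim})^2$, and the lower bound for the steepness follows. ∎

Together, the three theorems show that every limiting Stokes wave in finite depth satisfies

$$H<\mathcal S_\infty L\qquad\text{and}\qquad H<\alpha\,d_T,$$

and that neither constant can be lowered.
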